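\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}
\setenumerate{label={\normalfont(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{mainresult}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\let\rho=\varrho
\let\phi=\varphi
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{The optimal constant for unfriendly partitions of countable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every countable graph has a bipartition in which every vertex has at least a third of its neighbours in the other class. More generally, lists of $k\ge2$ colours always admit a colouring in which the proportion of monochromatic edges at each vertex is at most $2/(2k-1)$.

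Conversely, the constant $1/3$ is best possible, and so is $2/(2k-1)$ for correspondence colourings with any number $k$ of colours.
\end{abstract}

\maketitle

\section{Introduction}

\noindent A bipartition of the vertex set of a graph is \emph{unfriendly} if every vertex has at least as many neighbours in the other class as in its own. In a finite graph every maximum cut is unfriendly, and the same argument works for any number of classes~\cite{Lovasz}:

\begin{theorem}[Lov\'asz]\label{thm:lovasz}
Every finite graph has a $k$-colouring in which each vertex $v$ shares its colour with at most $d(v)/k$ of its neighbours.
\end{theorem}

Large complete graphs show that the constant $1/k$ is optimal. Cowan and Emerson~\cite{CE} conjectured that all infinite graphs have unfriendly partitions too, and Shelah and Milner~\cite{SM} found uncountable counterexamples. The countable case became known as the \emph{Unfriendly Partition Conjecture}. It has been verified for graphs with only finitely many vertices of infinite degree~\cite{AMP}, for rayless graphs~\cite{BDGS}, for graphs without a subdivided infinite clique~\cite{Berger}, for line graphs~\cite{KPS}, and for graphs in which no ray contains both infinitely many vertices of finite degree and infinitely many of infinite degree~\cite{AR}.

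Behind this conjecture lies a quantitative problem: which constant takes the place of $1/k$ when Theorem~\ref{thm:lovasz} is extended to all countable graphs? Shelah and Milner~\cite{SM} achieved $1/2$ with three colours. Anholcer, Bosek and Grytczuk~\cite{ABG} achieved $1/2$ with arbitrary lists of four colours. Haslegrave~\cite{Haslegrave} improved this to lists of three colours and, in general, to the constant $1/(k-1)$ for lists of $k\ge3$ colours. For bipartitions these arguments give nothing, and we know of no earlier result that guarantees every vertex any fixed positive proportion of neighbours in the other class. In this paper we determine the optimal proportion.

We work with the correspondence colourings of Dvo\v r\'ak and Postle~\cite{DP}, which include ordinary colourings and list colourings. Let $K:=\{0,\dots,k-1\}$. A \emph{$k$-correspondence} on a graph $G$ assigns to every ordered pair $(u,v)$ of adjacent vertices a permutation $\pi_{uv}$ of $K$, with $\pi_{vu}=\pi_{uv}^{-1}$. It is \emph{trivial} if all these permutations are the identity. An edge $uv$ is a \emph{conflict} of a colouring $\phi\colon V(G)\to K$ if $\pi_{uv}(\phi(u))=\phi(v)$. So for the trivial correspondence the conflicts are the monochromatic edges.

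Let $0\le\rho<1$. A vertex $v$ of finite degree is \emph{satisfied} by $\phi$ if at most $\rho\,d(v)$ of its edges are conflicts. A vertex of infinite degree is \emph{satisfied} if infinitely many of its edges are not conflicts. A colouring of a countable graph that satisfies all its vertices is a \emph{$\rho$-majority colouring}.

\begin{mainresult}\label{main:upper}
Let $k\ge2$. Every countable graph has a $\frac{2}{2k-1}$-majority colouring for every $k$-correspondence, and hence from any lists of size $k$.

In particular, every countable graph has a bipartition in which every vertex of finite degree has at least a third of its neighbours in the other class, and every vertex of infinite degree has infinitely many.
\end{mainresult}

Compared with Theorem~\ref{thm:lovasz}, we thus lose half a colour. Our second result says that this loss is necessary.

\begin{mainresult}\label{main:lower}
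For all $k\ge2$ and $\rho<\frac{2}{2k-1}$ there is a countable graph, whose finite degrees are bounded, with a $k$-correspondence that admits no $\rho$-majority colouring. For $k=2$ the correspondence can be chosen to be trivial.
\end{mainresult}

So the optimal proportion for bipartitions of countable graphs is exactly $1/3$, rather than the conjectured $1/2$, and it is attained. For $k\ge3$ the two theorems determine the optimal constant for correspondence colourings. They do not determine it for ordinary or list colourings, where they only place it between $1/k$ and $2/(2k-1)$. Theorem~\ref{thm:pieces} below shows that graphs like ours cannot raise the lower bound for ordinary colourings.

Our construction resembles one in the work of Knappe and Kurkofka~\cite{KK} on infinitely edge-connected graphs. To defeat any countable list of topological minors, they build a graph along a \emph{grain line}: a sequence of finite paths that pass through ever more of a common linearly ordered set of vertices. They then follow a hypothetical embedding into the depth of the grain line until some finite quantity has to exceed itself. We have finite sets in place of the common vertices and finite circuits in place of the paths, and we follow a hypothetical colouring to a contradiction of the same kind. The proof of Theorem~\ref{main:upper} reverses the construction: at the critical ratio, each vertex of infinite degree can either be satisfied in advance or be disregarded by all but finitely many of its neighbours.

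Section~\ref{sec:tools} collects notation and recalls grain lines. We prove Theorem~\ref{main:lower} in Section~\ref{sec:lower} and Theorem~\ref{main:upper} in Section~\ref{sec:upper}. These two sections can be read independently.

\section{Tools and terminology}\label{sec:tools}

\noindent Graphs are simple, and standard notation is as in~\cite{Diestel}. We write $[n]:=\{1,\dots,n\}$, and \emph{almost all} means all but finitely many. If $u$ has colour $c$ and $v$ is a neighbour of $u$, then $u$ \emph{blocks} the colour $\pi_{uv}(c)$ at $v$. For two colourings $\phi,\phi'$ we denote by $\phi\sd\phi'$ the set of vertices on which they differ.

List colourings reduce to correspondence colourings as follows. Identify each list of size $k$ with $K$. For every edge, the colours common to the lists of its endvertices define a partial injection of $K$, which we extend to a permutation. Then every monochromatic edge is a conflict.

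\subsection{Grain lines}

Grain lines were introduced in~\cite{Kurkofka} and developed in~\cite{KK}. An \emph{$x$--$y$ grain line} consists of a linearly ordered vertex set $L$, with minimum $x$ and maximum $y$, and a sequence of edge-disjoint $x$--$y$ paths with three properties. First, $L$ is the set of vertices that lie on precisely a final segment of the paths. Second, every other vertex lies on at most one path. Third, each path traverses the vertices of $L$ that occur on earlier paths in the order of $L$.

\begin{example}\label{ex:grain}
Order $L=\{x,v_1,v_2,\dots\}$ as $x<\dots<v_3<v_2<v_1$. Let the $m$th path be $xv_mv_{m-1}\dots v_1$ with every edge subdivided by a new vertex. This is an $x$--$v_1$ grain line.
\end{example}

This grain line resembles the skeleton of our construction. The vertex $x$ corresponds to a finite set $O$, each $v_n$ to a finite \emph{column} $X_n$, and the $m$th path to a finite \emph{layer} $P_m$. As the layers are finite, no finite set of them matters to a vertex in a column. And almost all layers meet any given column $X_p$ with $p>n$ before they meet $X_n$, which lets them coordinate their behaviour at $X_n$. A similar design appears in~\cite{KK}, but we need none of the theorems proved there.

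\subsection{Spaces of colourings}

If $V$ is countable and the sets $M(v)$ are finite and non-empty, then $\prod_{v\in V}M(v)$ is compact and metrisable in the product topology. A condition that involves only finitely many vertices defines a set that is closed and open. We shall use Baire's theorem in the following form: if a non-empty compact metrisable space is covered by countably many closed sets, then one of them has non-empty interior.

\section{Graphs without majority colourings below the critical ratio}\label{sec:lower}

\noindent Throughout this section we fix $k\ge2$ and $\rho<2/(2k-1)$. Choose an integer $w\ge1$ with
\begin{equation}\label{eq:w}
2w>\rho\,\bigl((2k-1)w+1\bigr),
\end{equation}
and put $W:=k^2w$. We first describe what the layers are to do. Then we derive Theorem~\ref{main:lower} from two key lemmas, whose proofs follow afterwards.

A \emph{type} is a sequence $\tau=(\tau_1,\dots,\tau_{k-1})$ of positive integers. For all $n\ge1$ and $\tau\in[n]^{k-1}$ take a set $X_{n,\tau}$ of $W\tau_{k-1}$ new vertices, called a \emph{cell}. The \emph{column} $X_n$ is the union of the cells $X_{n,\tau}$, and $X:=\bigcup_nX_n$. An \emph{input} is a colouring $\chi\colon X\to K$. It assigns to each cell the \emph{levels}
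\[
\ell^a_{n,\tau}:=\bigl\lfloor\,|\{x\in X_{n,\tau}:\chi(x)\ge a\}|\,/\,W\bigr\rfloor\qquad(a\in[k-1]).
\]

A \emph{node} is a sequence $\sigma$ of positive integers of length $0\le|\sigma|\le k-2$, and we put $a(\sigma):=k-1-|\sigma|$. Let $\tau$ be a node or a type. We write $\sigma\prec\tau$ if $\sigma$ is a proper initial segment of $\tau$, and then $\tau(\sigma)$ denotes the entry of $\tau$ that follows $\sigma$. The pairs $(\sigma,\tau(\sigma))$ with $\sigma\prec\tau$, ordered by $|\sigma|$, are the \emph{steps} of $\tau$. For $k=2$, the types are just positive integers and the empty sequence is the only node.

Given an input, layer $m$ keeps one \emph{counter} $s_{m,n}(\sigma)$ for each node $\sigma$ while it passes through the columns $n=m-1,\dots,1$. We define the counters together with the \emph{exposures} $e_{m,n}(\tau)$ of the types by downward recursion on $n$. Let $e_{m,m}(\tau):=\infty$, and for $n<m$ let
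\begin{align}
s_{m,n}(\sigma)&:=\max\Bigl\{\min\bigl(\tau(\sigma),\ \ell^{a(\sigma)}_{p,\tau},\ e_{m,p}(\tau)\bigr)\ :\ n<p\le m,\ \ \sigma\prec\tau\in[p]^{k-1}\Bigr\},\label{eq:s}\\
e_{m,n}(\tau)&:=\max\Bigl(0,\ \max_{\sigma\prec\tau}\bigl(\tau(\sigma)-s_{m,n}(\sigma)-2\bigr)\Bigr),\label{eq:e}
\end{align}
where $\max\emptyset:=0$. Note that $s_{m,n}(\sigma)\ge s_{m,p}(\sigma)$ whenever $n<p<m$.

Let $n<m$ and $s:=s_{m,n}(\sigma)$. We say that at $(m,n)$ the step $(\sigma,i)$ is
\[
\begin{array}{ll@{\qquad\quad}ll}
\emph{ahead}&\text{if }s\le i-3,&\emph{reached}&\text{if }s\ge i-1,\\[2pt]
\emph{current}&\text{if }i-1\le s\le2i,&\emph{passed}&\text{if }s\ge2i+2.
\end{array}
\]
The \emph{instruction} of layer $m$ for the cell $X_{n,\tau}$ is
\begin{itemize}
\item \emph{read}, if some step of $\tau$ is ahead, or equivalently if $e_{m,n}(\tau)\ge1$;
\item \emph{guess $a$}, where $a\in K$, if all steps of $\tau$ are reached, its last $a$ steps are passed, and, in case $a<k-1$, its $(a+1)$th step from the end is current.
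\end{itemize}
In all other cases there is no instruction. The instruction of layer $m$ for the cells of $X_m$ is always \emph{read}. The gaps between `ahead' and `reached', and between `current' and `passed', show that a cell receives at most one instruction from each layer. They also give:

\begin{observation}\label{obs:gap}
Let $n<m$. If two inputs yield distinct instructions of layer $m$ for a cell of $X_n$, then their counters $s_{m,n}(\sigma)$ differ by at least $2$ for some node $\sigma$.\qed
\end{observation}

\begin{proof}[Proof of Theorem~\ref{main:lower}]
In Section~\ref{sec:guess} we show that the layers cannot all be misled:

\begin{keylemma}\label{key:guess}
For every input $\chi$ there is a vertex $x\in X$ such that the instruction of almost all layers for the cell containing $x$ is to guess $\chi(x)$.
\end{keylemma}

In Section~\ref{sec:build} we show that the instructions can be enforced. Let $O$ be a set of $2(k-1)w$ further vertices.

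\begin{keylemma}\label{key:build}
There is a graph $\Gamma$ with a $k$-correspondence, trivial if $k=2$, such that $O\cup X$ is independent in $\Gamma$, the graph $\Gamma-(O\cup X)$ is a disjoint union of finite forests $P_1,P_2,\dots$, and the following hold.
\begin{enumerate}
\item\label{B1} All vertices outside $O\cup X$ have degree at most $(2k-1)w+1$. Every vertex of $O\cup X$ has neighbours in almost all $P_m$. The edges at $X$ carry the identity.
\item\label{B2} Let $\phi$ be a colouring that gives colour $0$ to all of $O$ and satisfies all vertices outside $O\cup X$. If, for the input $\phi|_X$, the instruction of layer $m$ for some cell is to guess $a$, then all neighbours of this cell in $P_m$ have colour $a$.
\end{enumerate}
\end{keylemma}

Let $\phi$ be as in~\ref{B2}, and let $x$ be given by Key Lemma~\ref{key:guess} for $\phi|_X$. Then $x$ has infinite degree, and as the $P_m$ are finite, almost all its edges are conflicts. Hence no colouring of $\Gamma$ that gives colour $0$ to all of $O$ satisfies all vertices outside $O$.

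Now take a set $U$ of $k|O|$ new vertices. For every subset $O'\subseteq U$ of size $|O|$ and every $c\in K$, take a new copy of $\Gamma$ and identify its set $O$ with $O'$. In this copy, precompose all $\pi_{uv}$ with $u\in O'$ with a permutation that sends $c$ to $0$. Every colouring of the resulting graph is constant on some $O'$, with value $c$ say, and therefore leaves a vertex in the copy for $(O',c)$ unsatisfied. If $k=2$ we use only the copies with $c=0$. Then the correspondence is trivial, and these copies suffice because we may swap the two colours.
\end{proof}

\subsection{Proof of Key Lemma~\ref{key:guess}}\label{sec:guess}

Fix an input $\chi$. A statement about pairs $(m,n)$ holds \emph{eventually} if there is an $N$ such that, for each $n\ge N$, it holds for almost all $m$. For a node $\sigma$ let
\[
\lambda(\sigma):=\sup\{\,t\in\mathbb N: s_{m,n}(\sigma)\ge t\text{ eventually}\,\}.
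\]
If $\lambda(\sigma)=\infty$, then by monotonicity $s_{m,n}(\sigma)\to\infty$ as $m\to\infty$, for \emph{every} fixed $n$. If $\lambda(\sigma)$ is finite, then the layers agree on a current step:

\begin{lemma}\label{lem:agree}
If $\lambda:=\lambda(\sigma)$ is finite, then the step $(\sigma,\lambda+1)$ is eventually current.
\end{lemma}

\begin{proof}
Eventually $s_{m,n}(\sigma)\ge\lambda$, so we have to show that eventually $s_{m,n}(\sigma)\le2\lambda+2$. Call $p$ \emph{high} if some $\tau\in[p]^{k-1}$ with $\sigma\prec\tau$ has $\min(\tau(\sigma),\ell^{a(\sigma)}_{p,\tau})\ge2\lambda+3$.

Consider such $p$ and $\tau$, and let $n<p<m$. Either $s_{m,p}(\sigma)\ge\lambda+1$, or else $e_{m,p}(\tau)\ge\lambda+1$ by~\eqref{eq:e}. In both cases \eqref{eq:s} gives $s_{m,n}(\sigma)\ge\lambda+1$. By the definition of $\lambda$, therefore, only finitely many $p$ are high. If $n$ exceeds all of them, then every term in~\eqref{eq:s} is at most $2\lambda+2$.
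\end{proof}

The following argument pushes every counter beyond each finite value and then refutes the value infinity. In this it resembles Kakutani's fixed-point-free shift of the unit ball of Hilbert space~\cite{Kakutani}.

\begin{proof}[Proof of Key Lemma~\ref{key:guess}]
Suppose that the assertion fails for $\chi$. Then:
\begin{equation}\label{eq:star}
\text{if almost all layers guess $a$ for some cell, then no vertex of that cell has colour $a$.}\tag{$*$}
\end{equation}
Call a node \emph{accessible} if all its steps are eventually reached. We claim that if $\sigma$ is accessible, then $\lambda$ is infinite at $\sigma$ and at all nodes extending $\sigma$. We apply induction on $a:=a(\sigma)$. It suffices to show that $\lambda(\sigma)=\infty$. Indeed, every node obtained by appending one entry to $\sigma$ is then accessible, and the induction hypothesis applies to it.

So suppose that $\lambda(\sigma)$ is finite. Put $i:=\lambda(\sigma)+1$, and obtain $\sigma'$ by appending $i$ to $\sigma$. By Lemma~\ref{lem:agree} there is an $N$, which we take larger than all entries of $\sigma'$, such that for each $n\ge N$ and almost all $m$, all steps of $\sigma'$ are reached and its last step is current. We show that eventually $s_{m,n}(\sigma)\ge i$, contrary to the definition of $\lambda(\sigma)$.

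If $a=1$, then $\sigma'$ is a type, and for each $n\ge N$ almost all layers guess $0$ for $X_{n,\sigma'}$. By~\eqref{eq:star}, all $Wi$ vertices of this cell have positive colours, so $\ell^1_{n,\sigma'}=i$. For every $m\ge N$ and $n<m$, the term of~\eqref{eq:s} with $p=m$ and $\tau=\sigma'$ now gives $s_{m,n}(\sigma)\ge i$.

If $a\ge2$, then $\sigma'$ is an accessible node with $a(\sigma')=a-1$. By induction, $\lambda$ is infinite at $\sigma'$ and at all nodes extending it. Let $n\ge N$ and $\sigma'\prec\tau\in[n]^{k-1}$. For almost all $m$ the last $a-1$ steps of $\tau$ are passed, and its remaining steps are those of $\sigma'$. So almost all layers guess $a-1$ for $X_{n,\tau}$, and \eqref{eq:star} yields $\ell^{a}_{n,\tau}=\ell^{a-1}_{n,\tau}$.

Now for each $n\ge N$ and almost all $m$ we have $s_{m,n}(\sigma')\ge i$. By~\eqref{eq:s} there are then $p$ and $\tau$ with $n<p\le m$ and $\sigma'\prec\tau\in[p]^{k-1}$ such that $\ell^{a-1}_{p,\tau}\ge i$ and $e_{m,p}(\tau)\ge i$. As $\ell^a_{p,\tau}=\ell^{a-1}_{p,\tau}$ and $\tau(\sigma)=i$, the same $p$ and $\tau$ show that $s_{m,n}(\sigma)\ge i$. This proves the claim.

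The empty node has no steps, so it is accessible, and $\lambda$ is infinite everywhere. Hence for every cell almost all layers guess $k-1$. By~\eqref{eq:star} no vertex has colour $k-1$. But then all levels $\ell^{k-1}_{p,\tau}$ vanish, and so do all counters of the empty node, a contradiction.
\end{proof}

\subsection{Proof of Key Lemma~\ref{key:build}}\label{sec:build}

Bosek and Katan~\cite{BK} used logical gates to construct a countable acyclic digraph without a majority $2$-colouring. In our setting edges act in both directions, and the slack in $\rho$ leaves many gates undetermined. We therefore use tree-shaped circuits whose values may be undefined.

The vertices of $O\cup X$ are the \emph{terminals}. A \emph{gadget} is a finite rooted tree of new vertices, its \emph{gates}, together with some edges from gates to terminals and a permutation for every edge. The \emph{sources} of a gate are its children and the terminals adjacent to it. Each gate may have at most $(2k-1)w$ sources.

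Given an input $\chi$, we assign \emph{values} from the leaves towards the root. A terminal $x\in X$ has value $\chi(x)$, and the terminals in $O$ have value $0$. A source $u$ of $v$ with value $c$ \emph{blocks} $\pi_{uv}(c)$ at $v$. A gate has value $a$ if every colour other than $a$ is blocked by at least $2w$ of its sources. There is at most one such $a$. If there is none, the gate has no value.

\begin{observation}\label{obs:value}
Suppose that a gadget lies in a graph in which its gates have no further neighbours. Let $\phi$ be a colouring that satisfies all these gates and gives colour $0$ to all of $O$. Then every gate that has a value for the input $\phi|_X$ has this value as its colour.
\end{observation}

\begin{proof}
Otherwise consider a counterexample farthest from the root. It has at least $2w$ conflicts and degree at most $(2k-1)w+1$, contrary to~\eqref{eq:w}.
\end{proof}

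The \emph{constant gadget} is a single gate joined to all of $O$, with permutations chosen so that each of the colours $0,\dots,k-2$ is blocked $2w$ times. Its value is always $k-1$. For $k=2$ these permutations are the identity.

All other gates will have at most $2k-1$ \emph{slots}, each consisting of $w$ sources. To \emph{feed} a gadget $g$ into a slot of a new gate $v$ through a permutation $\theta$, we take $w$ copies of $g$ that share only terminals, make their roots $u$ children of $v$, and put $\pi_{uv}:=\theta$. A slot \emph{blocks} a colour if all its sources do. So a gate has value $a$ as soon as each other colour is blocked by two slots. The constant gadget can be fed so as to block any colour we wish.

For $k=2$ we never need to feed through the transposition. Instead, we feed $g$ through the identity into two slots of an auxiliary gate, which has value $1-c$ whenever the root of $g$ has value $c$. We then feed this larger gadget through the identity. With this convention all permutations below are the identity when $k=2$.

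A \emph{test} is a gadget with two distinct colours designated as \emph{true} and \emph{false}. It is true, or false, for an input if its root has the respective value; it may be neither. A test can be fed so that it blocks one prescribed colour when true and another when false. It \emph{separates} two inputs if it is true for one and false for the other. The next lemma is Huffman's construction of hazard-free circuits~\cite{Huffman}, adapted to our gates.

\begin{lemma}\label{lem:interpolate}
Let $\cT$ be a finite set of tests, and let $I_1,I_0$ be sets of inputs such that every input in $I_1$ is separated from every input in $I_0$ by some test in $\cT$. Then there is a test that is true on $I_1$ and false on $I_0$, and in which every gate adjacent to $X$ lies in a copy of a test in $\cT$.
\end{lemma}

\begin{proof}
We negate a test by swapping its designated colours. The constant gadget provides tests that are always true or always false.

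Given three tests, take a new gate. Use the constant gadget to block each of the colours $2,\dots,k-1$ by two slots. Feed the three tests into the remaining three slots so that they block $0$ when true and $1$ when false. The gate has value $1$ if two of the tests are true, and value $0$ if two are false. Taking the third test to be always false, we obtain a conjunction: it is true if both its arguments are true, and false if at least one is false. Dually we obtain a disjunction.

For each $\chi\in I_1$ form the conjunction of all those tests in $\cT$ and their negations that are true for $\chi$. It is true for $\chi$ and false on all of $I_0$. Only finitely many conjunctions arise in this way, and their disjunction is as required.
\end{proof}

The only gates adjacent to $X$ will be the roots of copies of the following gadgets. Let $A$ be a set of $w$ vertices of one cell, and let $a,b$ be distinct colours. An \emph{$(A,a,b)$-probe} has a root with one slot equal to $A$, joined by edges that carry the identity. Its other $2k-2$ slots are fed by \emph{control tests} $t_{c,j}$, for $c\in[k-1]$ and $j\in\{1,2\}$, so that $t_{c,j}$ blocks $c$ when true and $0$ when false. We use the following \emph{settings} of the control tests.
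\begin{itemize}
\item \emph{Guess $g$}: the test $t_{c,j}$ is false if $c=g$, and true otherwise. Then every colour other than $g$ is blocked by two slots, so the root has value $g$.
\item \emph{Read}: the test $t_{c,j}$ is false if $c\in\{a,b\}$ and $j=1$, and true otherwise. Whether or not $0\in\{a,b\}$, the control slots then block $a$ and $b$ once each and every other colour twice. So the root has value $b$ if $\chi$ is constantly $a$ on $A$, and value $a$ if $\chi$ is constantly $b$ on $A$.
\end{itemize}
We regard the probe as a test with designated colours $a$ and $b$.

\begin{proof}[Proof of Key Lemma~\ref{key:build}]
Fix $m$. For $n=m,\dots,1$ we construct a finite set $\cT_n$ that consists of one $(A,a,b)$-probe for every $w$-subset $A$ of a cell of $X_n$ and all distinct colours $a,b$. We ensure that
\begin{equation}\label{eq:obey}
\parbox{.82\textwidth}{whenever layer $m$ has an instruction for a cell of $X_n$, the control tests of all probes in $\cT_n$ for this cell are in the setting of the same name.}
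\end{equation}
For $n=m$ we use constant control tests in the setting \emph{read}.

Let $n<m$, and put $\cT_{>n}:=\cT_{n+1}\cup\dots\cup\cT_m$. As part of the recursion we first prove:
\begin{equation}\label{eq:lip}
\parbox{.82\textwidth}{if no test in $\cT_{>n}$ separates the inputs $\chi$ and $\chi'$, then for every node $\sigma$ their counters $s_{m,n}(\sigma)$ differ by at most $1$.}
\end{equation}
It suffices to show that each term of the maximum in~\eqref{eq:s}, given by $p$ and $\tau$ say, differs by at most $1$ for $\chi$ and $\chi'$. The two exposures $e_{m,p}(\tau)$ are both infinite if $p=m$. Otherwise they differ by at most $1$, by~\eqref{eq:lip} for $p$. If one of them is $0$, then both terms lie in $\{0,1\}$ and we are done.

So assume that both exposures are positive. Then for both inputs the instruction for $X_{p,\tau}$ is \emph{read}. Suppose that their levels $\ell^{a(\sigma)}_{p,\tau}$ differ by at least $2$. Then $\chi$ and $\chi'$ differ on more than $W=k^2w$ vertices of this cell. So the cell has a $w$-subset $A$ on which both are constant, with distinct values $a$ and $b$. By~\eqref{eq:obey}, the $(A,a,b)$-probe in $\cT_p$ separates $\chi$ and $\chi'$, a contradiction. Hence the levels also differ by at most $1$, and so do the two terms. This proves~\eqref{eq:lip}.

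Now consider a control test needed for a probe in $\cT_n$. Let $I_1$ and $I_0$ be the sets of inputs for which \eqref{eq:obey} requires it to be true or false, respectively. An input from $I_1$ and one from $I_0$ yield distinct instructions. By Observation~\ref{obs:gap} and~\eqref{eq:lip}, some test in $\cT_{>n}$ separates them. So Lemma~\ref{lem:interpolate} supplies the control test, which completes the recursion.

Let $\Gamma$ be the union, over all $m$, of the gadgets in the sets $\cT_1,\dots,\cT_m$ constructed for $m$, chosen so that they share only terminals. Let $P_m$ be the forest formed by the gates constructed for $m$. Every vertex of $O\cup X_1\cup\dots\cup X_m$ has a neighbour in $P_m$, so \ref{B1} holds. Every gate of $P_m$ adjacent to a cell of $X_n$ is the root of a copy of a probe in $\cT_n$ for this cell. Hence \ref{B2} follows from~\eqref{eq:obey} and Observation~\ref{obs:value}.
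\end{proof}

\subsection{Ordinary colourings with more than two colours}

In the graphs just constructed, the vertices of finite degree induce a subgraph with finite components. For $k\ge3$, such examples need non-trivial correspondences:

\begin{theorem}\label{thm:pieces}
Let $k\ge3$, and let $G$ be a countable graph whose vertices of finite degree induce a subgraph with finite components. Then $G$ has a $\frac1k$-majority colouring for the trivial $k$-correspondence.
\end{theorem}

\begin{proof}
Call these components \emph{pieces}, and let $I$ be the set of vertices of infinite degree. Given $Z\subseteq I$, choose in each piece a vertex set $S$ that minimises
\[
k\bigl(|E(G[S])|+|E(S,Z)|\bigr)-\sum_{y\in S}d(y),
\]
breaking ties by a fixed linear order. Let $Z^*$ be the union of $Z$ and all these sets. By minimality, a vertex $y\notin I$ has at most $d(y)/k$ neighbours in $Z^*$ if $y\in Z^*$, and at least $d(y)/k$ otherwise. Whether a given vertex lies in $Z^*$ depends only on the intersection of $Z$ with some finite set.

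A \emph{$Z$-witness} for $x\in I$ is a neighbour $v$ such that exactly one of $x,v$ lies in $Z^*$. Suppose that $x\in I\setminus Z$ has only finitely many $Z$-witnesses, and add $x$ to $Z$. In a piece without a witness for $x$, the value of the chosen set stays the same and no other value drops. So $Z^*$ changes in only finitely many vertices. Thus $x$ acquires infinitely many witnesses, and every vertex that had infinitely many still does.

We partition $I$ into finite, possibly empty, blocks $B_0,B_1,\dots$ while growing two sets $Z_0,Z_1$. Initially $B_0=Z_0=Z_1=\emptyset$. At stage $j$ let $a\in\{0,1\}$ be the parity of $j$. As long as some vertex of $B_j$ has only finitely many $Z_a$-witnesses, add it to $Z_a$. Now all vertices of $B_a\cup B_{a+2}\cup\dots\cup B_j$ have infinitely many $Z_a$-witnesses, and we select a new one for each. Let $B_{j+1}$ consist of the vertices of $I$, not yet in a block, on which the membership of the selected witnesses in $Z_a^*$ depends. Add to it the first unused vertex in a fixed enumeration of $I$, if there is one. Later $Z_a$ gains vertices only from $B_{j+2},B_{j+4},\dots$, so the selected witnesses remain witnesses, also in the limit.

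In the end $Z_0$ and $Z_1$ are disjoint, and every vertex in a block of parity $a$ has infinitely many $Z_a$-witnesses. As the pieces are finite, we can greedily label them with $0$ and $1$ so that infinitely many of these witnesses lie in $I$ or in pieces labelled $a$. Give $Z_0$ colour $0$, $Z_1$ colour $1$, and the rest of $I$ colour $2$. In a piece labelled $a$, give colour $a$ to the vertices of $Z_a^*$. Colour its other vertices with the other $k-1$ colours so as to minimise the number of monochromatic edges at the piece.

The witnesses satisfy the vertices of $I$. In a piece labelled $a$, the vertices of colour $a$ are satisfied by the choice of $Z_a^*$. Any other vertex $y$ of the piece has at most $(k-1)d(y)/k$ neighbours not coloured $a$, and hence at most $d(y)/k$ of its own colour.
\end{proof}

We do not know whether the assumption on the components can be dropped.

\section{Majority colourings at the critical ratio}\label{sec:upper}

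\noindent For the rest of the paper, $G$ is a countable graph with a $k$-correspondence, $\eta:=1/(2k-1)$ and $\rho:=2\eta$. The choice of $\eta$ is explained by the identities
\begin{equation}\label{eq:eta}
\frac{1-\eta}{k-1}=\frac{1+\eta}{k}=\rho.
\end{equation}

\subsection{Overview of the proof of Theorem~\ref{main:upper}}

A vertex of finite degree can give up one colour if a proportion $\eta$ of its neighbours is known to block that colour. Alternatively, it can disregard a proportion $\eta$ of its neighbours, if each of them is confined to two colours. These are the two sides of~\eqref{eq:eta}. We use the first option to satisfy as many vertices of infinite degree as possible in advance. The second then ensures that each remaining one influences only finitely many neighbours (Key Lemma~\ref{key:plan}).

Next we find a compact set of colourings within which each remaining vertex of infinite degree can be recoloured at the cost of changes in a prescribed finite set (Key Lemma~\ref{key:flex}). Finally, we pass to a minimal subset in which each such vertex either keeps this freedom or is always satisfied, and we find our colouring there by Baire's theorem.

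\subsection{Making influence locally finite}

A \emph{plan} $(X,M,H)$ consists of a set $X$ of vertices of infinite degree, non-empty sets $M(v)\subseteq K$ for all $v\in V(G)$ with $|M(x)|=2$ for $x\in X$, and a locally finite spanning subgraph $H$ of $G$. We write $Y:=V(G)\setminus X$ and $\Omega:=\prod_vM(v)$.

For a vertex $y$ of finite degree and $c\in K$, the \emph{penalty} $p(y,c)$ is the number of edges $zy\in E(G)\setminus E(H)$ with $c\in\pi_{zy}(M(z))$. For all other $y\in Y$ put $p(y,c):=0$. Given $\phi\in\Omega$, the \emph{cost} of $c$ at $y\in Y$ is $p(y,c)$ plus the number of neighbours of $y$ in $H$ that block $c$ at $y$. We call $\phi$ \emph{stable at $y$} if $\phi(y)$ has least cost among the colours in $M(y)$, and \emph{stable} if it is stable at all $y\in Y$. The stable colourings form a closed subset of $\Omega$.

Satisfying a vertex by deleting its colour from the lists of infinitely many neighbours is the method of~\cite{ABG,Haslegrave}. In the next proof we do this only where the neighbours can afford it.

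\begin{keylemma}\label{key:plan}
There is a plan $(X,M,H)$ whose stable colourings satisfy all vertices outside $X$.
\end{keylemma}

\begin{proof}
Let $I$ and $F$ be the sets of vertices of infinite and of finite degree. Consider triples $(I_0,F_0,\psi)$ with $I_0\subseteq I$, $F_0\subseteq F$ and $\psi\colon I_0\to K$. Call an edge $xy$ \emph{safe} if $x\in I_0$, $y\in F_0$ and $\pi_{xy}(\psi(x))=0$. We require that every $x\in I_0$ has infinitely many safe edges and that every $y\in F_0$ has at least $\eta\,d(y)$. By Zorn's lemma there is such a triple that is maximal under extension. Put $X:=I\setminus I_0$. We claim:
\begin{enumerate}[label=(\arabic*)]
\item\label{P1} every $x\in X$ has only finitely many neighbours in $F_0$;
\item\label{P2} for every finite $S\subseteq X$, only finitely many $y\in F\setminus F_0$ have at least $\eta\,d(y)$ neighbours in $S$.
\end{enumerate}
If \ref{P1} fails for $x$, then $\pi_{yx}(0)$ is the same colour for infinitely many neighbours $y\in F_0$. We could add $x$ to $I_0$ with this colour. If \ref{P2} fails for $S$, then infinitely many of the vertices $y$ in question have the same neighbourhood $S'$ in $S$ and define the same map $x\mapsto\pi_{yx}(0)$ on $S'$. We could add these $y$ to $F_0$, add $S'$ to $I_0$, and extend $\psi$ by this map. Both contradict maximality.

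Let $M(x):=\{\psi(x)\}$ for $x\in I_0$ and $M(x):=\{0,1\}$ for $x\in X$. Let $M(y):=K\setminus\{0\}$ for $y\in F_0$ and $M(y):=K$ for $y\in F\setminus F_0$. Enumerate $X$ as $x_1,x_2,\dots$. The edges of $H$ are the edges of $G$ within $F$, those between $X$ and $F_0$, and those edges $x_ny$ for which $y\in F\setminus F_0$ has at least $\eta\,d(y)$ neighbours among $x_1,\dots,x_n$. By \ref{P1} and~\ref{P2}, $H$ is locally finite.

Let $\phi\in\Omega$ be stable. Safe edges are not conflicts, so the vertices of $I_0$ are satisfied. Let $y\in F$. The number of conflicts at $y$ is at most the cost of $\phi(y)$, and hence at most the average cost of the colours in $M(y)$. To the sum of these costs, an edge from $y$ to $X$ that is not in $H$ contributes at most $2$, a safe edge contributes $0$, and any other edge at $y$ contributes at most $1$.

If $y\in F_0$, there are no edges of the first kind, so the average is at most $(1-\eta)d(y)/(k-1)$. If $y\notin F_0$, there are at most $\eta\,d(y)$ of them: if $x_ny$ is such an edge with $n$ maximum, then $y$ has fewer than $\eta\,d(y)$ neighbours among $x_1,\dots,x_n$. So the average is at most $(1+\eta)d(y)/k$. By~\eqref{eq:eta}, $y$ is satisfied in both cases.
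\end{proof}

\subsection{Flexible sets of colourings}

Fix a plan as in Key Lemma~\ref{key:plan}. From now on all colourings lie in $\Omega$. Suppose that a finite set $R_x\subseteq Y$ has been chosen for every $x\in X$. Then $x$ is \emph{flexible} in a set $\cC\subseteq\Omega$ if for every $\phi\in\cC$ there is a $\phi'\in\cC$ with
\[
x\in\phi\sd\phi'\subseteq R_x\cup\{x\}.
\]

\begin{keylemma}\label{key:flex}
The sets $R_x$ can be chosen so that there is a non-empty closed set of stable colourings in which every $x\in X$ is flexible.
\end{keylemma}

We prepare the proof with two lemmas.

\begin{lemma}\label{lem:limit}
If $x$ is flexible in $\cC$, then it is flexible in the closure of $\cC$. If $x$ is flexible in every member of a chain of sets, then it is flexible in their intersection.
\end{lemma}

\begin{proof}
Let $\phi_j\in\cC$ converge to $\phi$, and choose $\phi_j'$ for $\phi_j$ as in the definition. A subsequence of the $\phi'_j$ converges, and its limit serves for $\phi$. For the second assertion, note that a given $\phi$ has only finitely many candidates $\phi'$. If each member of a chain contains one of them, then one of them lies in all members.
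\end{proof}

For a finite set $B\subseteq Y$ let $E_B(\phi)$ be the sum of $\sum_{y\in B}p(y,\phi(y))$ and the number of conflicts in $H$ with an endvertex in $B$. Call $\phi$ \emph{$B$-optimal} if $E_B(\phi)\le E_B(\phi')$ whenever $\phi\sd\phi'\subseteq B$. If $\phi\sd\phi'\subseteq B\subseteq B'$, then
\[
E_{B'}(\phi)-E_{B'}(\phi')=E_B(\phi)-E_B(\phi').
\]
So $B'$-optimal colourings are $B$-optimal. Being $\{y\}$-optimal is the same as being stable at $y$. For each $B$ the $B$-optimal colourings form a non-empty closed set. By compactness, some colouring $\phi^*$ is $B$-optimal for all finite $B\subseteq Y$.

Colourings like $\phi^*$, and the fact that finitely many changes repair them after one vertex has been recoloured, go back to Aharoni, Milner and Prikry~\cite{AMP}. We need a version in which the region of repair does not depend on the colouring.

\begin{lemma}\label{lem:repair}
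For every $x\in X$ and every finite $B\subseteq Y$ there is a finite set $R$ with $B\subseteq R\subseteq Y$ and the following property. For every stable $R$-optimal colouring $\phi$ there is a stable $B$-optimal colouring $\phi'$ with $x\in\phi\sd\phi'\subseteq R\cup\{x\}$.
\end{lemma}

\begin{proof}
Let $d:=d_H(x)$. Put $B_0:=B\cup(N_H(x)\cap Y)$ and $B_{i+1}:=B_i\cup(N_H(B_i)\cap Y)$, and let $R:=B_{2d+1}$. Given $\phi$, let $\mu_i$ be the minimum of $E_R(\chi)$ over all $\chi$ with $x\in\phi\sd\chi\subseteq B_i\cup\{x\}$. Recolouring $x$ changes $E_R$ by at most $d$, and $\phi$ is $R$-optimal. Hence
\[
E_R(\phi)+d\ \ge\ \mu_0\ \ge\ \mu_1\ \ge\ \dots\ \ge\ \mu_{2d+1}\ \ge\ E_R(\phi)-d .
\]
As the $\mu_i$ are integers, $\mu_i=\mu_{i+1}$ for some $i\le2d$.

Let $\phi'$ attain the minimum $\mu_i$. Then it also attains $\mu_{i+1}$, so it is $B_{i+1}$-optimal. In particular, it is $B$-optimal and stable at all vertices of $B_{i+1}$. A vertex $y\in Y\setminus B_{i+1}$ neither lies in $B_i\cup\{x\}$ nor has an $H$-neighbour there. So $\phi'$ is stable at $y$ because $\phi$ is.
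\end{proof}

\begin{proof}[Proof of Key Lemma~\ref{key:flex}]
Enumerate $X$ as $x_1,x_2,\dots$. Put $R_0:=\emptyset$, let $R_n$ be given by Lemma~\ref{lem:repair} for $x_n$ and $B=R_{n-1}$, and set $R_{x_n}:=R_n$. The lemma gives a map $T_n^1\colon\phi\mapsto\phi'$ from the stable $R_n$-optimal colourings to the stable $R_{n-1}$-optimal ones. Let $T_n^0$ be the inclusion between the same two sets. For finite $N\le|X|$, let $\cC_N$ be the set of the stable colourings
\[
\phi_\alpha:=T_1^{\alpha_1}\circ T_2^{\alpha_2}\circ\dots\circ T_N^{\alpha_N}(\phi^*)\qquad\bigl(\alpha\in\{0,1\}^N\bigr).
\]
Thus the vertices are treated in the order $x_N,\dots,x_1$, as on the paths in Example~\ref{ex:grain}.

Suppose that $\alpha$ and $\beta$ differ only in position $n$. Then $\phi_\alpha$ and $\phi_\beta$ arise from one colouring by maps that change only vertices in $R_n\cup\{x_1,\dots,x_n\}$. Moreover, $\phi_\alpha(x_j)\ne\phi^*(x_j)$ if and only if $\alpha_j=1$, and likewise for $\beta$. As $|M(x_j)|=2$, it follows that $x_n\in\phi_\alpha\sd\phi_\beta\subseteq R_n\cup\{x_n\}$. So $x_1,\dots,x_N$ are flexible in $\cC_N$.

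If $X$ is finite, then $\cC_{|X|}$ is as desired. Otherwise let $\cD_N$ be the closure of $\bigcup_{N'\ge N}\cC_{N'}$. By compactness and Lemma~\ref{lem:limit}, the set $\bigcap_N\cD_N$ is as desired.
\end{proof}

\subsection{Satisfying every vertex}

\begin{proof}[Proof of Theorem~\ref{main:upper}]
Take the plan from Key Lemma~\ref{key:plan} and the sets $R_x$ from Key Lemma~\ref{key:flex}. We have to find a stable colouring that satisfies all vertices of $X$.

Call a non-empty closed set $\cC$ of stable colourings \emph{good} if every $x\in X$ is flexible in $\cC$ or is satisfied by all colourings in $\cC$. By Key Lemma~\ref{key:flex} a good set exists. The intersection of a chain of good sets is non-empty by compactness. It is also good: each $x\in X$ either is satisfied throughout some member of the chain, or is flexible in all members and hence, by Lemma~\ref{lem:limit}, in their intersection. So by Zorn's lemma there is a minimal good set $\cC$.

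For $\phi\in\cC$ let $[\phi]$ be the set of colourings in $\cC$ that differ from $\phi$ in only finitely many vertices. Every vertex that is flexible in $\cC$ is flexible in $[\phi]$, and hence in its closure. So this closure is good, and minimality shows that
\begin{equation}\label{eq:dense}
[\phi]\text{ is dense in }\cC\text{ for every }\phi\in\cC.
\end{equation}

Suppose that no colouring in $\cC$ satisfies all of $X$. Then $\cC$ is covered by the countably many closed sets
\[
\cC(x,c,A):=\{\phi\in\cC:\ \phi(x)=c,\text{ and every vertex in }N_G(x)\setminus A\text{ blocks $c$ at }x\},
\]
where $x\in X$, $c\in M(x)$ and $A\subseteq V(G)$ is finite. By Baire's theorem, one such set $\cC(x,c,A)$ has non-empty interior in $\cC$. By~\eqref{eq:dense}, every colouring in $\cC$ differs in only finitely many vertices from a member of this set. Hence, in \emph{every} colouring in $\cC$, almost all neighbours of $x$ block $c$ at $x$.

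The members of $\cC(x,c,A)$ do not satisfy $x$, so $x$ is flexible in $\cC$. Therefore
\[
\cC':=\{\phi\in\cC:\phi(x)\ne c\}
\]
is a non-empty closed proper subset of $\cC$, and all its members satisfy $x$. Any other $x'\in X$ that is flexible in $\cC$ is flexible in $\cC'$, because $x\notin R_{x'}\cup\{x'\}$. The remaining vertices of $X$ are satisfied throughout $\cC$. So $\cC'$ is good, contrary to the minimality of $\cC$.
\end{proof}

\end{document}
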